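\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Variational Integrators and Product Formulas of High Order:\\ a Subexponential Construction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Composition is the standard way to raise the order of a structure-preserving scheme. It yields the explicit symplectic integrators of mechanics and the product formulas of quantum simulation. The classical constructions of order $p$ use a number of substeps that is exponential in $p$, and the number of order conditions is exponential as well. We show that exponential growth is not necessary: $p^{O(\log p/\log\log p)}$ real substeps, none longer than the full step, suffice. We correct the error on the level of the object that generates the scheme. There it can be removed by extrapolation, and a bang-bang control converts the extrapolation weights into step sizes. As a consequence, explicit variational integrators for analytic potentials and product formulas for bounded Hamiltonians reach accuracy $\varepsilon$ at a cost that is quasi-polynomial in $\log(1/\varepsilon)$.
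\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{composition method} advances a differential equation by applying one simple scheme, or its inverse, several times with different step sizes. If the simple scheme is symplectic, volume preserving or unitary, then so is the composition. The price is the number of substeps, and this paper concerns the growth of that number with the order. In our construction, as in \emph{discrete variational mechanics}, approximations are made, and errors are measured, on the object that generates a map, and the map is derived afterwards.

\paragraph{The Cost of High Order.}
Starting from a symmetric scheme of order two, the triple jump \cite{CG,Suz,Yos} reaches the even order $p$ with $3^{p/2-1}$ substeps. Suzuki's recursion \cite{Suz} uses $5^{p/2-1}$. For small $p$ one does better by solving the order conditions numerically: the orders $6$, $8$ and $10$ are attained with $7$, $15$ and $31$ substeps (see \cite{BCM,HLW}). However, the number of these conditions grows like $\varphi^p/p$, where $\varphi$ is the golden ratio. A count of equations and unknowns therefore suggests that exponential growth cannot be avoided. The same exponential factor limits the efficiency of Hamiltonian simulation by product formulas \cite{BACS,CSTWZ}.

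We prove that this suggestion is false. For every $p\ge16$ there is a composition of order $p$ with at most
\begin{equation}\label{eq:bound}
S(p):=p^{\,9+18\log p/\log\log p}
\end{equation}
substeps. Here and below, logarithms of numbers are to base two. The coefficients are real, have modulus at most one, and depend neither on the differential equation nor on the simple scheme. We do not determine the exact growth rate; in particular, it remains open whether polynomially many substeps suffice.

\paragraph{Extrapolation and Discrete Mechanics.}
Richardson extrapolation reaches order $p$ at a cost quadratic in $p$ (see \cite{KW}), but a linear combination of symplectic maps is in general not symplectic. The approach of Ober-Bl\"obaum, Junge and Marsden \cite{OJM}, which builds on \cite{MW}, works with actions instead of maps. They discretize the action, so that the structure of the scheme comes without conditions on the coefficients, and they obtain the order by comparison with the exact discrete action. On this level linear combinations are harmless, and concatenating steps amounts to adding actions.

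Our construction has a similar order of operations. For an arbitrary scheme the role of the action is taken by its logarithm, which we call the \emph{generator}. We first express the generator of the error as a linear combination of generators of known compositions. We then replace the real weights by sums of rescaled copies with weights $\pm1$. Finally we realize the sum of these generators as a product. One such round multiplies the length by a polynomial in $p$ and the order by about $\sqrt{\log p}$.

\paragraph{Related Work.}
Composition and splitting methods are surveyed in \cite{BCM,HLW}. Improved families and optimized coefficients are given in \cite{McL,Mor,SS}, and the relation to control theory is developed in \cite{BLM}. We are not aware of an earlier subexponential bound that holds for all orders.

The ingredients of the proof have the following sources. That errors of order $k$ behave linearly up to order $2k$ underlies the work on extrapolated symplectic methods in \cite{BCR,CM}. Well-conditioned extrapolation weights were introduced for multi-product formulas in \cite{LKW}. Lemma~\ref{lem:bang} is a classical fact on Markov's moment problem \cite{KN}. Lemma~\ref{lem:add} is an integer variant of the triple jump, and product formulas with integer coefficients appear in \cite{SoSt}. Correcting a word by a second word that approximates its error is the pattern of the Solovay--Kitaev algorithm \cite{DN}, where the word depends on the given matrices. We include proofs of all four lemmas in \S\ref{sec:constr}.

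\paragraph{Outline.}
In \S\ref{sec:setting} we recall composed discrete actions and set up the algebra of generators. The three steps of the construction and the main result, Theorem~\ref{thm:main}, are in \S\ref{sec:constr}. In \S\ref{sec:appl} we derive cost estimates for variational integrators and for Hamiltonian simulation.

\section{Composition Methods and Their Generators}\label{sec:setting}

\subsection{Discrete Mechanics}\label{sec:dm}

\paragraph{The Discrete Lagrangian.}
For the Lagrangian $L(q,\dot q)=\frac12|\dot q|^2-V(q)$ and a step size $h\neq0$, let
\[
L_d(q_0,q_1,h)=\frac{|q_1-q_0|^2}{2h}-\frac h2\big(V(q_0)+V(q_1)\big).
\]
The relations $v_0=-D_1L_d$ and $v_1=D_2L_d$ define the \emph{St\"ormer--Verlet map} $\Phi_h:(q_0,v_0)\mapsto(q_1,v_1)$. It consists of a half kick $v\mapsto v-\frac h2\nabla V(q)$, a drift $q\mapsto q+hv$, and another half kick. It is explicit and symplectic, and $\Phi_h^{-1}=\Phi_{-h}$.

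\paragraph{Composed Actions.}
Given nonzero numbers $a_1,\dots,a_s$, consider the discrete action
\begin{equation}\label{eq:action}
\sum_k\sum_{i=1}^sL_d(q_k^{i-1},q_k^i,a_ih),\qquad q_k^s=q_{k+1}^0 .
\end{equation}
Stationarity with respect to an interior node says that the momenta of the two adjacent substeps agree. The discrete Euler--Lagrange equations of \eqref{eq:action} are therefore the composition $\Phi_{a_sh}\circ\dots\circ\Phi_{a_1h}$.

An affine combination of such actions would still give a variational integrator, and extrapolation would give it a high order. It would no longer be of the form \eqref{eq:action}, however, and explicitness would be lost. Our task is to obtain the effect of such a combination from concatenation alone.

\subsection{The Algebra of Generators}

\paragraph{Formal Series.}
Let $\cA$ be the real algebra of formal series in noncommuting symbols $Y_1,Y_2,\dots$, where $Y_j$ has degree $j$. Let $\cA_k$ be the ideal of series that contain only terms of degree at least $k$, so that $\cA_k\cA_l\subset\cA_{k+l}$. For $k\ge1$ the set $G_k=1+\cA_k$ is a group, and $\exp:\cA_k\to G_k$ is a bijection with inverse $\log$. Both maps respect congruences modulo any $\cA_l$. We call $\log F$ the \emph{generator} of $F\in G_1$.

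For $\lambda\in\R$, the \emph{dilation} $\delta_\lambda$ multiplies the terms of degree $d$ by $\lambda^d$. It is an algebra homomorphism and commutes with $\exp$ and $\log$. The \emph{basic scheme} and the \emph{exact flow} are
\[
\Phi=\exp(Y_1+Y_2+\cdots)\qquad\text{and}\qquad e^X,\quad X:=Y_1 .
\]

\begin{definition}[Words and their order]
A \emph{word of length $s$} is a product
\begin{equation}\label{eq:word}
W=(\delta_{\gamma_1}\Phi)^{\sigma_1}\cdots(\delta_{\gamma_s}\Phi)^{\sigma_s},\qquad 0<\gamma_i\le1,\quad\sigma_i=\pm1 .
\end{equation}
It is \emph{of order $p$} if $W\equiv e^X \bmod \cA_{p+1}$. Its \emph{defect} is $Z=\log(e^XW^{-1})$.
\end{definition}

Products of words are words, and their lengths add. If $W$ is a word, then $W^{-1}$ and $\delta_\lambda W$, $0<\lambda\le1$, are words of the same length. The defect is the counterpart of the difference between the exact and the approximate discrete Lagrangian: $W$ is of order $p$ exactly when $Z\in\cA_{p+1}$.

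\begin{problem}[Length of compositions]\label{prob}
Does the least length of a word of order $p$ grow exponentially with $p$?
\end{problem}

\subsection{The Formal vs.\ the Concrete Schemes}

\begin{lemma}\label{lem:transfer}
Let the word \eqref{eq:word} be of order $p$.
\begin{itemize}
\item[(i)] Let $\Phi_h(z)$ be smooth in $(h,z)$ with $\Phi_h(z)=z+hf(z)+O(h^2)$. Then $\Phi_{\gamma_sh}^{\sigma_s}\circ\dots\circ\Phi_{\gamma_1h}^{\sigma_1}$ agrees with the time-$h$ flow of $f$ up to $O(h^{p+1})$.
\item[(ii)] Let $A_1,\dots,A_K$ be bounded operators and $\Phi(h)=e^{hA_1}\cdots e^{hA_K}$. Then
\[
\Phi(\gamma_1h)^{\sigma_1}\cdots\Phi(\gamma_sh)^{\sigma_s}=e^{h(A_1+\dots+A_K)}+O(h^{p+1}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
In case (ii), write the logarithm of the Taylor series of $\Phi(h)$ as $\sum_jh^jy_j$, so that $y_1=A_1+\dots+A_K$. The substitution $Y_j\mapsto h^jy_j$ is an algebra homomorphism. It sends $\delta_\gamma\Phi$ to the series of $\Phi(\gamma h)$, it sends $e^X$ to the series of $e^{hy_1}$, and it sends $\cA_{p+1}$ to multiples of $h^{p+1}$.

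In case (i), apply the same argument to the Taylor series of the operator $g\mapsto g\circ\Phi_h$ on smooth functions. Its coefficients are differential operators, and $y_1=f\cdot\nabla$. Passing to these operators reverses the order of composition. The claim follows by taking for $g$ the coordinate functions.
\end{proof}

\section{Raising the Order of a Composition}\label{sec:constr}

Throughout this section the target order $p\ge1$ is fixed.

\subsection{Extrapolation of the Defect}

\paragraph{Bounded Weights.}
We need extrapolation weights of bounded size. We obtain them from Markov's inequality: a real polynomial $P$ of degree at most $p$ satisfies $\max_I|P'|\le 2p^2|I|^{-1}\max_I|P|$ on every compact interval $I$.

\begin{lemma}\label{lem:weights}
There are positive integers $n_0,\dots,n_p\le16p^4$ and real numbers $c_0,\dots,c_p$ with $\sum_j|c_j|\le2$ such that
\[
P(0)=\sum_{j=0}^pc_jP(1/n_j)
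\]
for every polynomial $P$ of degree less than $p$.
\end{lemma}

\begin{proof}
Let $N=4p^2$ and $I=[0,1/N]$. Every point of $I$ lies within $N^{-2}$ of a node $1/n$ with $N\le n\le N^2$. By Markov's inequality,
\[
\max_I|P|\le\max_{N\le n\le N^2}|P(1/n)|+\frac{2p^2N}{N^2}\max_I|P| .
\]
The last coefficient equals $\frac12$, so $|P(0)|\le2\max_n|P(1/n)|$. By the separation theorem, the functional $P\mapsto\frac12P(0)$ lies in the convex hull of the functionals $P\mapsto\pm P(1/n)$. These belong to a space of dimension $p$. By Carath\'eodory's theorem, $p+1$ of them suffice.
\end{proof}

\paragraph{Comparison Words.}
The defect of $W$ involves the exact flow, which is not available. We compare $W$ with its own refinements instead, and set
\[
U_n=(\delta_{1/n}W)^n\,W^{-1},\qquad n\ge1 .
\]
If $W$ has length $s$, then $U_n$ is a word of length $(n+1)s$.

\begin{lemma}[Extrapolated defect]\label{lem:defect}
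Let $W$ be of order $k-1\ge1$, with defect $Z$. Then $U_n\in G_k$ for all $n$, and
\[
Z\equiv\sum_{j=0}^pc_j\log U_{n_j}\mod\cA_{p+1}.
\]
\end{lemma}

\begin{proof}
We have $\log W=X+\sum_{d\ge k}E_d$ with $E_d$ homogeneous of degree $d$. For real $\eta$ define
\[
U(\eta)=\exp\Big(X+\sum_{d\ge k}\eta^{d-1}E_d\Big)\,W^{-1}.
\]
Then $U(\eta)\in G_k$ and $U(1/n)=U_n$. Since $k\ge2$, we also have $\log U(0)=Z$.

Consider a term of degree $d$ in the expansion of $\log U(\eta)$. Its dependence on $\eta$ comes from factors $\eta^{d_i-1}E_{d_i}$ with $\sum_id_i\le d$. The component of degree $d$ is therefore a polynomial in $\eta$ of degree less than $d$. Apply Lemma~\ref{lem:weights} to the coefficient of each monomial of degree at most $p$.
\end{proof}

\subsection{Real Weights as Bang-Bang Controls}

Inverting a word multiplies its generator by $-1$, but there is no operation on words that multiplies it by an arbitrary real number. Dilations can imitate such a multiplication. Finding them is a control problem for the system $\dot x_j=t^ju(t)$, in which a constant control is to be replaced by one with values $0$ and $1$.

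\begin{lemma}[Bang-bang weights]\label{lem:bang}
For every $c\in[-1,1]$ there are $r\le p+2$ numbers $\lambda_i\in(0,1]$ and signs $\tau_i=\pm1$ such that
\begin{equation}\label{eq:moments}
\sum_{i=1}^r\tau_i\lambda_i^d=c,\qquad d=1,\dots,p .
\end{equation}
Consequently, for every $U\in G_1$,
\[
c\log U\equiv\sum_{i=1}^r\log\big((\delta_{\lambda_i}U)^{\tau_i}\big)\mod\cA_{p+1}.
\]
\end{lemma}

\begin{proof}
Changing all signs if necessary, we may assume $c\ge0$. The reachable set
\[
\mathcal R=\Big\{\Big(\int_0^1t^ju(t)\,dt\Big)_{j=0}^p\ :\ u\text{ measurable},\ 0\le u\le1\Big\}\subset\R^{p+1}
\]
is convex, and it is compact by weak-$*$ compactness. Among its points whose first $p$ coordinates are those of the control $u\equiv c$, choose one with the largest last coordinate. Let $u^*$ be a control that reaches it.

This point is not interior to $\mathcal R$, so it has a supporting hyperplane. Hence there is a nonzero polynomial $P$ of degree at most $p$ such that $u^*$ maximizes $\int_0^1Pu\,dt$. It follows that, almost everywhere, $u^*=1$ where $P>0$ and $u^*=0$ where $P<0$. Since $P$ changes sign at most $p$ times, $u^*$ is the indicator function of at most $\lfloor p/2\rfloor+1$ disjoint intervals $[\alpha_i,\beta_i]\subset[0,1]$. For $1\le d\le p$ we obtain
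\[
\sum_i(\beta_i^d-\alpha_i^d)=d\int_0^1t^{d-1}u^*(t)\,dt=d\int_0^1t^{d-1}c\,dt=c .
\]
Discarding endpoints equal to zero gives \eqref{eq:moments}.

For the second statement, note that $\log((\delta_\lambda U)^\tau)=\tau\,\delta_\lambda\log U$. The component of degree $d$ of $\log U$ is thus multiplied by the left side of \eqref{eq:moments}.
\end{proof}

\subsection{Sums of Generators}

If $F_1,\dots,F_M\in G_k$, the generator of their product is the sum of their generators modulo $\cA_{2k}$. This alone would double the order in each round. We gain more by using a longer product, in which only integer powers of the $F_j$ may occur.

\begin{lemma}[Addition of generators]\label{lem:add}
Let $m\ge2$ and $\nu_m=\prod_{r=2}^m(2^r-2)$, so that $\nu_m\ge2$. For $F_1,\dots,F_M\in G_k$ there is a product $\Psi$ of at most $2^{m^2}M$ factors $F_j^{\pm1}$ such that
\[
\log\Psi\equiv\nu_m\sum_{j=1}^M\log F_j\mod\cA_{(m+1)k}.
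\]
\end{lemma}

\begin{proof}
Write $B_j=\log F_j\in\cA_k$ and $B=\sum_jB_j$. Define
\[
\Psi_1(t)=e^{tB_1}\cdots e^{tB_M},\qquad \Psi_{r+1}(t)=\Psi_r(t)^{2^{r+1}}\,\Psi_r(2t)^{-1}.
\]
The coefficient of $t^j$ in $\log\Psi_r(t)$ is a homogeneous polynomial of degree $j$ in $B_1,\dots,B_M$, so it lies in $\cA_{jk}$. With $\nu_1=1$, we claim that
\[
\log\Psi_r(t)=\nu_r\,tB+O(t^{r+1}).
\]
This is clear for $r=1$. Suppose $\log\Psi_r(t)=\nu_rtB+t^{r+1}E+O(t^{r+2})$. Up to $O(t^{r+2})$, the two factors of $\Psi_{r+1}(t)$ have the generators
\[
2^{r+1}\nu_rtB+2^{r+1}t^{r+1}E\qquad\text{and}\qquad-2\nu_rtB-2^{r+1}t^{r+1}E .
\]
Their linear terms commute, so all commutators in the Baker--Campbell--Hausdorff series are $O(t^{r+2})$. The terms containing $E$ cancel, and the linear term is $(2^{r+1}-2)\nu_rtB=\nu_{r+1}tB$. This proves the claim. Hence $\Psi=\Psi_m(1)$ satisfies the stated congruence.

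For a positive integer $t$, the element $\Psi_r(t)$ is a product of $b_rMt$ factors $F_j^{\pm1}$, where $b_1=1$ and $b_{r+1}=(2^{r+1}+2)b_r\le2^{r+2}b_r$. Therefore $b_m\le2^{(m-1)(m+4)/2}\le2^{m^2}$.
\end{proof}

\subsection{The Length of the Composition}

We now combine the three steps.

\begin{proposition}[Multiplication of the order]\label{prop:round}
Let $m\ge2$ and $k\ge2$, and let $W$ be a word of length $s$ and order $k-1$. Then there is a word $W'$ of length at most $2^{m^2+7}p^6s$ and of order $k'-1$, where
\[
k'=\min\{p+1,\ (m+1)k\}.
\]
\end{proposition}

\begin{proof}
Let $Z$ be the defect of $W$. By Lemma~\ref{lem:defect},
\[
\frac1{\nu_m}Z\equiv\sum_{j=0}^p\frac{c_j}{\nu_m}\log U_{n_j}\mod\cA_{p+1}.
\]
Since $|c_j|\le2\le\nu_m$, Lemma~\ref{lem:bang} applies to each term. We obtain words $F_1,\dots,F_M$, each of the form $(\delta_\lambda U_{n_j})^{\pm1}$, with $M\le(p+1)(p+2)\le6p^2$ and
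\[
\nu_m\sum_{i=1}^M\log F_i\equiv Z\mod\cA_{p+1}.
\]
Each $F_i$ lies in $G_k$ and has length at most $(16p^4+1)s\le17p^4s$.

Let $\Psi$ be the product given by Lemma~\ref{lem:add}. Then $\log\Psi\equiv Z\bmod\cA_{k'}$, and so
\[
W':=\Psi W\equiv e^ZW=e^X\mod\cA_{k'} .
\]
The length of $W'$ is at most $(1+102\cdot2^{m^2}p^6)\,s\le2^{m^2+7}p^6s$.
\end{proof}

The following theorem answers Problem~\ref{prob} in the negative.

\begin{theorem}[Subexponential length]\label{thm:main}
For every $p\ge16$ there is a word of order $p$ whose length is at most
\[
S(p)=p^{\,9+18\log p/\log\log p}.
\]
\end{theorem}

\begin{proof}
Let $m=\lfloor\sqrt{\log p}\rfloor$. Then $m\ge2$ and $2^{m^2}\le p$. One application of Proposition~\ref{prop:round} thus multiplies the length by at most $128p^7\le p^9$.

Start from $W=\Phi$, which has length one and order one, so that $k=2$. After $J$ applications we have $k=\min\{p+1,\,2(m+1)^J\}$. Order $p$ is reached for $J=\lceil\log p/\log(m+1)\rceil$. Since $m+1>\sqrt{\log p}$, we have $J\le1+2\log p/\log\log p$. The final length is at most $p^{9J}\le S(p)$.
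\end{proof}

\begin{remark}
For large $p$, the words of Theorem~\ref{thm:main} have far fewer coefficients than there are order conditions. This is possible because a round cancels the defect as a whole and never addresses the conditions one at a time.
\end{remark}

\section{Implementation and Applications}\label{sec:appl}

\subsection{Implementation}

The coefficients are determined once for each $p$. The weights of Lemma~\ref{lem:weights} solve a linear program, the dilations of Lemma~\ref{lem:bang} solve $p$ moment equations, and the product of Lemma~\ref{lem:add} is explicit. Every $\gamma_i$ is a product of numbers $1/n_j$ and of such dilations.

The result is an asymptotic one. We have not optimized the constants in \eqref{eq:bound}, which improves on the triple jump only at orders of several hundred. The estimates below count evaluations in exact arithmetic and do not include the computation of the coefficients. We state them in terms of
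\[
Q_C(\ell)=\ell^{\,C\log\ell/\log\log\ell},\qquad\ell\ge16 .
\]

\subsection{Applications}

\subsubsection{Explicit Variational Integrators}

\begin{corollary}\label{cor:var}
For every $p\ge16$ there are $s\le S(p)$ nonzero numbers $a_i\in[-1,1]$ such that, for every smooth potential $V$, the action \eqref{eq:action} generates an explicit symplectic integrator of order $p$ with $s$ force evaluations per step.

If $V$ is real analytic near a given solution on $[0,T]$, then one of these integrators approximates the solution with error at most $\varepsilon$ using at most $C\,Q_C(\ell)$ force evaluations. Here $\ell=\max\{16,\log(1/\varepsilon)\}$, and $C$ does not depend on $\varepsilon$.
\end{corollary}

\begin{proof}
Take the word of Theorem~\ref{thm:main} and put $a_i=\sigma_i\gamma_i$. Since $\Phi_h^{-1}=\Phi_{-h}$, the first statement follows from \S\ref{sec:dm} and Lemma~\ref{lem:transfer}(i). Adjacent half kicks share their force evaluation.

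For the second statement, choose $\rho,\beta>0$ such that $f=(v,-\nabla V(q))$ is holomorphic, Lipschitz and bounded by $\beta$ on the complex $\rho$-neighborhood of the orbit. Let $h_0=\rho/(8s\beta)$, and let $z$ lie within $\rho/2$ of the orbit. For complex $|h|\le h_0$, each substep moves a point by at most $2\beta|h|$. The composition and the exact flow are thus holomorphic in $h$, and both move $z$ by at most $\rho/4$. Their difference vanishes to order $p+1$ at $h=0$. By the Schwarz lemma it is at most $\rho\,(|h|/h_0)^{p+1}$.

Now take $r=\lceil2T/h_0\rceil=O(s)$ steps of size $T/r$. Each local error is at most $\rho\,2^{-p-1}$. Propagating these errors with the exact flow gives a global error $O(s\,2^{-p})$, with a constant independent of $p$. For large $p$ we have $s\le2^{p/2}$, so this error is small. By induction on the steps, the numerical solution therefore stays within $\rho/2$ of the orbit. Hence $p=O(\ell)$ gives accuracy $\varepsilon$, at the cost of $rs+1=O(S(p)^2)$ evaluations.
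\end{proof}

\paragraph{Other Basic Schemes.}
By Lemma~\ref{lem:transfer}(i), the numbers $a_i$ give order $p$ with any symmetric basic scheme. With the implicit midpoint rule they yield diagonally implicit symplectic Runge--Kutta methods with at most $S(p)$ stages. They can also replace the triple jump in the extended phase space integrators of \cite{Tao}.

\subsubsection{Hamiltonian Simulation}

Let $H=H_1+\dots+H_K$ be a sum of bounded self-adjoint operators, and let $\Gamma=\sum_j\|H_j\|$. A \emph{product formula} is a product of operators $e^{-i\theta H_j}$ with real $\theta$. Optimizing over Suzuki's formulas gives accuracy $\varepsilon$ at time $t$ with an overhead $2^{O(\sqrt{\log(\Gamma t/\varepsilon)})}$ over linear cost in $t$ \cite{BACS}. Logarithmic overheads are known for algorithms that use ancillary registers \cite{LC,LKW}. Theorem~\ref{thm:main} gives a quasi-polylogarithmic overhead for product formulas themselves.

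\begin{corollary}\label{cor:sim}
There is an absolute constant $C$ with the following property. Let $\Gamma t\ge1$, $\varepsilon>0$ and $\ell=\max\{16,\log(\Gamma t/\varepsilon)\}$. Then $e^{-itH}$ is approximated in norm, with error at most $\varepsilon$, by a product formula with at most
\[
K\,\Gamma t\;Q_C(\ell)
\]
factors. The formula depends on $H$ only through $K$ and $\Gamma$.
\end{corollary}

\begin{proof}
Let $W(h)$ be the product of Lemma~\ref{lem:transfer}(ii), formed with $A_j=-iH_j$ and the word of Theorem~\ref{thm:main}. It has $Ks$ unitary factors. Since $\gamma_i\le1$, the Leibniz rule gives $\|W^{(p+1)}(h)\|\le(s\Gamma)^{p+1}$ for real $h$. The same bound holds for $e^{-ihH}$. By Taylor's theorem,
\[
\|W(h)-e^{-ihH}\|\le\frac{2(s\Gamma h)^{p+1}}{(p+1)!},\qquad h>0 .
\]
Take $r=\lceil2s\Gamma t\rceil$ and $h=t/r$, so that $s\Gamma h\le\frac12$. Errors of unitary factors add, and therefore
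\[
\|W(h)^r-e^{-itH}\|\le\frac{2s}{(p+1)!}\,\Gamma t\,2^{-p}.
\]
There is an absolute $p_0\ge16$ such that $2S(p)\le(p+1)!$ for all $p\ge p_0$. For $p=\max\{p_0,\lceil\ell\rceil\}$ the error is at most $\varepsilon$. The number of factors is $Ksr\le3K\Gamma t\,S(p)^2$, which has the stated form.
\end{proof}

\section{Conclusions and Future Directions}

We have shown that compositions of order $p$ do not need exponentially many substeps. The correction is carried out on generators, where extrapolation is compatible with the structure of the scheme, and it is then converted back into a composition. The resulting coefficients are universal and bounded by one. They give explicit variational integrators and product formulas whose cost is quasi-polynomial in the number of correct digits. The following questions remain open.

\paragraph{Polynomial Length.}
A word of order $p$ has length at least $p$. Indeed, for the scalar scheme $\Phi(h)=1+h$, a word of length $s$ is a rational function whose numerator and denominator degrees sum to at most $s$. Such a function approximates $e^h$ to order at most $s$. We do not know whether the least length is bounded by a polynomial in $p$.

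\paragraph{The Limit of the Recursion.}
The cost in Lemma~\ref{lem:add} cannot be made subexponential in $m$. Suppose that a product of integer powers of $e^A$ and $e^B$, for free symbols $A$ and $B$, equals $e^{\nu(A+B)}$ up to degree $m$, with $\nu\ne0$. Comparing the terms linear in $B$ gives integers $x_i,y_i$ with
\[
\sum_iy_ix_i^{\,j-1}=\frac{\nu^j}{j},\qquad j=1,\dots,m .
\]
Hence $\nu$ is an integer divisible by every prime up to $m$. The number of factors is at least $|\nu|$, and so it is exponential in $m$. A round of polynomial cost can therefore use only $m=O(\log p)$, and a polynomial bound will need a different way of adding generators.

\paragraph{Moderate Orders.}
It would be useful to know whether optimized versions of a single round give competitive methods at the orders used in high-precision computations.

\begin{small}
\begin{thebibliography}{99}

\bibitem{BLM} K. Beauchard, A. Laurent and F. Marbach, Control theory and splitting methods, arXiv:2407.02127.

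\bibitem{BACS} D. W. Berry, G. Ahokas, R. Cleve and B. C. Sanders, Efficient quantum algorithms for simulating sparse Hamiltonians, \emph{Comm. Math. Phys.} 270 (2007), 359--371.

\bibitem{BCM} S. Blanes, F. Casas and A. Murua, Splitting methods for differential equations, \emph{Acta Numerica} 33 (2024), 1--161.

\bibitem{BCR} S. Blanes, F. Casas and J. Ros, Extrapolation of symplectic integrators, \emph{Celestial Mech. Dynam. Astronom.} 75 (1999), 149--161.

\bibitem{CM} R. P. K. Chan and A. Murua, Extrapolation of symplectic methods for Hamiltonian problems, \emph{Appl. Numer. Math.} 34 (2000), 189--205.

\bibitem{CSTWZ} A. M. Childs, Y. Su,ial M. C. Tran, N. Wiebe and S. Zhu, Theory of Trotter error with commutator scaling, \emph{Phys. Rev. X} 11 (2021), 011020.

\bibitem{CG} M. Creutz and A. Gocksch, Higher-order hybrid Monte Carlo algorithms, \emph{Phys. Rev. Lett.} 63 (1989), 9--12.

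\bibitem{DN} C. M. Dawson and M. A. Nielsen, The Solovay--Kitaev algorithm, \emph{Quantum Inf. Comput.} 6 (2006), 81--95.

\bibitem{HLW} E. Hairer, C. Lubich and G. Wanner, \emph{Geometric Numerical Integration}, 2nd ed., Springer, 2006.

\bibitem{KW} D. I. Ketcheson and U. bin Waheed, A comparison of high order explicit Runge--Kutta, extrapolation, and deferred correction methods in serial and parallel, arXiv:1305.6165.

\bibitem{KN} M. G. Krein and A. A. Nudelman, \emph{The Markov Moment Problem and Extremal Problems}, Amer. Math. Soc., 1977.

\bibitem{LC} G. H. Low and I. L. Chuang, Optimal Hamiltonian simulation by quantum signal processing, \emph{Phys. Rev. Lett.} 118 (2017), 010501.

\bibitem{LKW} G. H. Low, V. Kliuchnikov and N. Wiebe, Well-conditioned multiproduct Hamiltonian simulation, arXiv:1907.11679.

\bibitem{MW} J. E. Marsden and M. West, Discrete mechanics and variational integrators, \emph{Acta Numerica} 10 (2001), 357--514.

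\bibitem{McL} R. I. McLachlan, Families of high-order composition methods, \emph{Numer. Algorithms} 31 (2002), 233--246.

\bibitem{Mor} M. E. S. Morales et al., Selection and improvement of product formulae for best performance of quantum simulation, arXiv:2210.15817.

\bibitem{OJM} S. Ober-Bl\"obaum, O. Junge and J. E. Marsden, Discrete mechanics and optimal control: an analysis, \emph{ESAIM Control Optim. Calc. Var.} 17 (2011), 322--352; arXiv:0810.1386.

\bibitem{SS} M. Sofroniou and G. Spaletta, Derivation of symmetric composition constants for symmetric integrators, \emph{Optim. Methods Softw.} 20 (2005), 597--613.

\bibitem{SoSt} A. T. Sornborger and E. D. Stewart, Higher-order methods for simulations on quantum computers, \emph{Phys. Rev. A} 60 (1999), 1956--1965.

\bibitem{Suz} M. Suzuki, Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations, \emph{Phys. Lett. A} 146 (1990), 319--323.

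\bibitem{Tao} M. Tao, Explicit symplectic approximation of nonseparable Hamiltonians: algorithm and long time performance, \emph{Phys. Rev. E} 94 (2016), 043303.

\bibitem{Yos} H. Yoshida, Construction of higher order symplectic integrators, \emph{Phys. Lett. A} 150 (1990), 262--268.

\end{thebibliography}
\end{small}

\end{document}
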